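# Reciprocity for odd two-dimensional Galois representations with no hypothesis at $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khare conjectured that every integral compatible system of mod $p$ Galois representations is motivic, with no assumption on weights or conductors. He proved this for abelian systems. We prove it for odd two-dimensional systems over $\mathbf Q$ whose Frobenius traces satisfy a subexponential growth bound, which every motivic system satisfies. We also prove that a single $p$-adic representation occurring in the completed cohomology of modular curves is classical as soon as its Frobenius polynomials have integral coefficients in a number field and satisfy the same bound. This is a non-abelian analogue of the theorem of Waldschmidt and Henniart. In both results the de Rham property is a conclusion.

## 1. Introduction

### 1.1. The problem and previous results

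Let $L$ be a number field. Following Khare [Kh1, Definition 1], a two-dimensional *$L$-integral compatible system* over $\mathbf Q$ consists of:

- a finite set $S$ of primes, and polynomials $X^2-a_rX+d_r\in\mathcal O_L[X]$ for the primes $r\notin S$;
- continuous semisimple representations $\rho_\lambda:G_{\mathbf Q}\to GL_2(\mathbf F_\lambda)$, for all but finitely many primes $\lambda$ of $L$.

If $\lambda$ has residue characteristic $p$ and $r\notin S\cup\{p\}$, one requires that $\rho_\lambda$ be unramified at $r$ and that $\rho_\lambda(\mathrm{Frob}_r)$ have characteristic polynomial $X^2-a_rX+d_r \bmod\lambda$. Nothing is assumed at $p$. The system is *odd* if complex conjugation has determinant $-1$ in every $\rho_\lambda$.

Khare conjectured, in any dimension and over any number field, that such systems are motivic [Kh1, Conjecture 1]. He also conjectured that they lift to $\lambda$-adic systems, have bounded conductor, and are pure when irreducible [Kh1, Conjecture 2]. A parallel question goes back to Serre [Se1, Chapter I]: does a single $p$-adic representation with algebraic Frobenius polynomials belong to a compatible system?

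The best previous results known to me are the following.

* **Abelian systems.** Khare proved his conjectures in dimension one [Kh1], and then for abelian semisimple systems [Kh2].
* **A single abelian representation.** An abelian semisimple $p$-adic representation with Frobenius polynomials over a number field comes from algebraic Hecke characters. This is due to Waldschmidt [Wa] and Henniart [He], following Serre [Se1].
* **Odd two-dimensional systems with prescribed weights.** Khare and Wintenberger [KW, I, Theorem 10.1] proved modularity for odd irreducible $\lambda$-adic systems that are assumed to be crystalline for large $p$, with Hodge–Tate weights independent of $\lambda$. The deduction from Serre's conjecture is a pigeonhole argument in a fixed space of modular forms, so it needs the weights to be bounded in advance.
* **A single two-dimensional representation with a condition at $p$.** The classicality theorems of Kisin [Ki2], Emerton [Em2] and Pan [Pa1, Pa2] assume that the representation is de Rham at $p$.

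I know of no earlier reciprocity theorem for general odd two-dimensional representations that dispenses with these weight or de Rham hypotheses.

### 1.2. Results

For $\alpha\in\mathcal O_L$ put $\operatorname{ht}(\alpha)=\log\max(1,\max_\sigma|\sigma\alpha|)$, where $\sigma$ runs over the complex embeddings of $L$. A family $(\alpha_r)$ indexed by primes has *moderate growth* if
$$\operatorname{ht}(\alpha_r)=O(r^{\delta_0})\qquad\text{for some }\delta_0<1/12 .$$
Any polynomial bound $|\sigma\alpha_r|\le r^C$ is more than enough.

A family of polynomials $X^2-a_rX+d_r$ is *classical* if there are an integer $i\geq0$ and a normalized Hecke eigenform $h$ on some $\Gamma_1(N)$, cuspidal or Eisenstein, of weight $\kappa\ge1$ and character $\psi$, such that
$$a_r=r^i a_r(h),\qquad d_r=\psi(r)\,r^{\kappa-1+2i}\qquad\text{for almost all } r. \tag{1}$$

**Theorem A.** *Let $(\rho_\lambda)$ be an odd two-dimensional $L$-integral compatible system over $\mathbf Q$. If the traces $a_r$ have moderate growth, then its Frobenius polynomials are classical. Consequently Conjectures 1 and 2 of* [Kh1] *hold for this system.*

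By reduction, Theorem A also applies to odd integral $\lambda$-adic systems that are strictly compatible in the sense of [Se1]. If their traces have moderate growth, their semisimple members are automatically de Rham, with weights independent of $\lambda$.

For the second theorem, fix one prime $\lambda\mid p$ of $L$. Let $\rho:G_{\mathbf Q}\to GL_2(L_\lambda)$ be continuous and unramified almost everywhere, with Frobenius polynomials $X^2-a_rX+d_r$. We say that $\rho$ *occurs in completed cohomology* if, for some tame level $K^p$, the completed cohomology $\widetilde H^1(K^p,L_\lambda)$ of the modular curves contains $v\ne0$ with
$$T_rv=a_rv,\qquad rS_rv=d_rv\qquad\text{for almost all }r.$$
Here $T_r$ and $S_r$ are normalized to have eigenvalues $a_r(h)$ and $\psi(r)$ on an eigenform $h$ of weight two and character $\psi$.

**Theorem B.** *Suppose that $\rho$ occurs in completed cohomology. If $a_r,d_r\in\mathcal O_L$ for almost all $r$, and both have moderate growth, then the Frobenius polynomials of $\rho$ are classical. In particular, $\rho^{ss}$ is de Rham at $p$ and belongs to a compatible system.*

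**Corollary C.** *Let $p>2$, and let $\rho:G_{\mathbf Q}\to GL_2(L_\lambda)$ be continuous, odd and unramified almost everywhere. Assume that*

1. *$\bar\rho|_{G_{\mathbf Q(\mu_p)}}$ is absolutely irreducible;*
2. *$(\bar\rho|_{G_{\mathbf Q_p}})^{ss}$ is not of the form $\eta_1\oplus\eta_2$ with $\eta_1/\eta_2\in\{1,\chi^{\pm1}\}$, where $\chi$ is the mod $p$ cyclotomic character.*

*If $a_r,d_r\in\mathcal O_L$ for almost all $r$, and both have moderate growth, then $\rho$ is a Tate twist of the representation attached to a cuspidal newform.*

Indeed, Emerton [Em2, Theorems 1.2.1 and 1.2.3] proved that such a $\rho$ satisfying 1 and 2 occurs in completed cohomology; see also [Pa1, §6]. Corollary C is thus a Fontaine–Mazur theorem in which the de Rham condition is replaced by a condition on Frobenius elements.

**What is not proved.** Moderate growth is necessary for (1). However, it is not among Khare's hypotheses, and I do not know how to derive it from compatibility. Theorem A shows that any odd two-dimensional counterexample to Conjecture 1 over $\mathbf Q$ must have $\operatorname{ht}(a_r)>r^{1/13}$ for infinitely many $r$. Even representations, other base fields and higher dimensions are not treated.

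### 1.3. Method

From the Frobenius polynomials we form a $q$-series $f$. In both theorems we show that $f$ is algebraic over the field generated by the Eisenstein series $E_2,E_4,E_6$. Section 3 shows that a weighted homogeneous relation of this kind forces (1).

For Theorem A, Serre's conjecture makes the derivative of $f$ a modular form modulo many primes $p$, but of weight as large as $p^2$. A first auxiliary function reduces the weight to $O(p)$, after a fixed twist. A second gives the algebraic relation.

For Theorem B, locally analytic vectors show that $f$ is congruent modulo $p^t$ to a quasimodular form of weight $O(t)$. We combine this with a nearly optimal Sturm bound for quasimodular forms.

Several ideas have antecedents. Perelli and Zannier [PZ] combined Siegel's lemma with congruences modulo all primes, and Craig [Cr] plays such congruences against growth for quasimodular forms. Calegari [Ca] combined $p$-adic and archimedean convergence of $q$-series; see also [CDT]. The operators $F\mapsto U_\ell(\Delta^jF)$ used below are modelled on the Cartier operators of automata theory. The passage to locally analytic vectors is as in [Em1, Pa1].

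## 2. Preliminaries

Fix $L\subset\overline{\mathbf Q}\subset\mathbf C$. Write $F[n]$ for the coefficient of $q^n$ in a series $F$. Put
$$\theta=q\,\frac{d}{dq},\qquad (U_rF)[n]=F[rn],\qquad (V_rF)(q)=F(q^r).$$

### 2.1. Growth and Siegel's lemma

Let $\Sigma$ be a nonempty finite set of primes. Let $a_r,d_r\in\mathcal O_L$, for $r\notin\Sigma$, have moderate growth, with $d_r\neq0$. The associated *Euler series* $f=\sum_{n\ge1}a_nq^n$ is defined by
$$\sum_{n\geq1} a_nn^{-s}=\prod_{r\notin\Sigma}(1-a_rr^{-s}+d_rr^{-2s})^{-1}. \tag{2}$$
We may assume $\delta_0>0$. Fix $\delta$ with $\delta_0<\delta<1/12$. Since $n$ has $O(\log n)$ prime factors, we have $\operatorname{ht}(a_n)\ll n^\delta$.

Say that $F\in\mathcal O_L[[q]]$ has *size at most $B$* if $\operatorname{ht}(F[n])\le B(n+1)^\delta$ for all $n$. The series $E_2,E_4,E_6,\Delta$ and $\theta^if$, for $i\ge0$, have finite size. A product of $D$ series of size at most $B$ has size at most $D(B+1/\delta)$, because its $n$th coefficient is a sum of at most $(n+1)^D$ products.

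**Lemma 1.** *Let $R\ge2$ and $B\ge1$. Let $F_1,\dots,F_R\in\mathcal O_L[[q]]$ be linearly independent over $L$ and of size at most $B$. Then some $\mathcal O_L$-linear combination of them has the form $F=\alpha q^n+O(q^{n+1})$, with*
$$\alpha\ne0,\qquad n\ge R/3,\qquad \log|N_{L/\mathbf Q}\alpha|\ll_{L,\delta}Bn^\delta .$$

*Proof.* Require the first $R'=\lfloor R/2\rfloor$ coefficients of $F=\sum c_jF_j$ to vanish. There are at least twice as many unknowns as equations. Siegel's lemma over $L$ therefore gives a nonzero solution in $\mathcal O_L$ with $\operatorname{ht}(c_j)\ll BR^\delta+\log R$. By independence, $F\ne0$. Its order $n$ is at least $R'\ge R/3$, and
$$\operatorname{ht}(\alpha)\le\log R+\max_j\operatorname{ht}(c_j)+B(n+1)^\delta\ll Bn^\delta.\qquad\square$$

### 2.2. Quasimodular forms

We recall some standard facts; see [Za, §5]. Let $M_k(N)$ be the space of holomorphic modular forms of weight $k$ on $\Gamma_1(N)$. It has a basis in $\mathbf Z[[q]]$, so we may take coefficients in any field of characteristic zero. Put
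$$QM_k(N)=\bigoplus_{j\geq0}M_{k-2j}(N)E_2^j,\qquad QM_{\le W}(N)=\bigoplus_{k\le W}QM_k(N).$$
These sums are direct inside the ring of $q$-series. In particular, $E_2,E_4,E_6$ are algebraically independent. We have
$$\dim QM_{\le W}(N)\ll_N(W+1)^3. \tag{3}$$

The ring of quasimodular forms carries three derivations: $\theta$, the derivation $\partial=12\,\partial/\partial E_2$, and the derivation $H$ that multiplies a form by its weight. They satisfy
$$[\partial,\theta]=H,\qquad [H,\theta]=2\theta,\qquad[H,\partial]=-2\partial. \tag{4}$$
Consequently
$$\partial\theta^ah=a(a+\kappa-1)\theta^{a-1}h\qquad(h\in M_\kappa(N),\ a\ge1). \tag{5}$$

The function $E_2-3/(\pi\operatorname{Im}z)$ transforms with weight two. This has two consequences.

* If $\ell\mid N$, then $U_\ell$ preserves $M_k(N)$ and $QM_k(N)$, and $\partial U_\ell=\ell U_\ell\partial$.
* If $\zeta$ is a root of unity and $d\ge1$, then $E_2(\zeta q^d)-d^{-1}E_2(q)$ is a modular form of weight two on a congruence subgroup.

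## 3. Algebraic Euler series are classical

We use the unbounded denominators theorem of Calegari, Dimitrov and Tang [CDT, Theorem 1.0.1]: *a modular form of integral weight on a finite index subgroup of $SL_2(\mathbf Z)$, with expansion in $\mathbf Z[[q]]$, is modular for a congruence subgroup.*

Write $\mathbf E=(E_2,E_4,E_6)$.

**Proposition 2.** *Let $f$ be an Euler series as in §2.1. Suppose that $P(\mathbf E,f)=0$ for a nonzero $P\in\overline{\mathbf Q}[X_1,X_2,X_3,Y]$ that is homogeneous when the variables have weights $2,4,6,k$, with $k\in\mathbf Z$. Then the polynomials $X^2-a_rX+d_r$ are classical.*

*Proof.* **Step 1: extending the derivations.** Let $\mathcal K=\overline{\mathbf Q}(\mathbf E)$, and let $\mathcal K'$ be its algebraic closure inside $\overline{\mathbf Q}((q))$. The derivation $\theta$ preserves $\mathcal K'$. The derivations $\partial$ and $H$ extend uniquely to $\mathcal K'$, and (4) remains valid by uniqueness.

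Factors of a weighted homogeneous polynomial are weighted homogeneous, so we may take $P$ irreducible. Then $P_Y(\mathbf E,f)\ne0$, and Euler's identity gives $Hf=kf$. In the same way, a modular form in $\overline{\mathbf Q}[[q]]$ of any level satisfies a weighted homogeneous equation over $\overline{\mathbf Q}[E_4,E_6]$. It therefore lies in $\mathcal K'$, is killed by $\partial$, and is multiplied by its weight under $H$.

Let $\sigma$ be the substitution $q\mapsto\zeta q^d$. By §2.2, it maps $\mathcal K$ into $\mathcal K'$, and hence maps $\mathcal K'$ into itself. We have
$$\partial\sigma=d^{-1}\sigma\partial,\qquad H\sigma=\sigma H. \tag{6}$$
Indeed, each side is a derivation along $\sigma$. The identities hold on $E_2,E_4,E_6$, and so hold on the algebraic extension $\mathcal K'$.

The projector $\Pi_r=V_rU_r$ is the average of the substitutions $q\mapsto\zeta q$ with $\zeta^r=1$. It therefore preserves $\mathcal K'$ and commutes with $\partial$ and $H$.

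**Step 2: $\partial$ acts as a multiple of $\theta^{-1}$.** Put $a_r=d_r=0$ for $r\in\Sigma$, and let $f_i=\sum a_nn^{-i}q^n$ for $i\ge0$. The series $u=f_i$ satisfies
$$\Pi_ru=r^{-i}a_rV_ru-r^{-2i}d_rV_r^2u\qquad\text{for every prime }r. \tag{7}$$

Every Laurent series satisfying (7) is a scalar multiple of $f_i$. To see this, note that (7) gives $u[\pm n]=a_nn^{-i}u[\pm1]$ for $n\geq 1$. Taking $r\in\Sigma$ gives $u[0]=0$. For $r\notin\Sigma$, at least one of $a_r$ and $a_{r^2}=a_r^2-d_r$ is nonzero. As $u$ has only finitely many terms of negative degree, $u[-1]=0$.

If $f_i\in\mathcal K'$, then (6) shows that $\partial f_i$ satisfies (7) with $i+1$ in place of $i$. Thus
$$\partial f_i=\mu_if_{i+1}\qquad\text{for some }\mu_i\in\overline{\mathbf Q}.$$
As long as $\mu_0,\dots,\mu_{i-1}$ are nonzero, we obtain $f_i\in\mathcal K'$ and $Hf_i=(k-2i)f_i$.

**Step 3: some $\mu_i$ is zero.** Suppose not. Applying $[\partial,\theta]=H$ to $f_{i+1}$ gives $\mu_i-\mu_{i+1}=k-2i-2$. Hence $\mu_i\sim i^2$, and $|\mu_0\cdots\mu_{i-1}|$ grows faster than $C^i\,i!$ for every $C$.

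Choose $q_0$ with $0<|q_0|<1$ at which $P_Y(\mathbf E,f)$ does not vanish. By the implicit function theorem there is a holomorphic function $\Phi$ near $\mathbf E(q_0)\in\mathbf C^3$ with $P(X,\Phi(X))=0$ and $\Phi(\mathbf E(q_0))=f(q_0)$. Implicit differentiation expresses $\partial^if$ and $(12\,\partial/\partial X_1)^i\Phi$ by the same element of $\overline{\mathbf Q}[X,Y,1/P_Y]$. Cauchy's estimate therefore gives
$$|\mu_0\cdots\mu_{i-1}f_i(q_0)|=|(\partial^if)(q_0)|\ll C^i\,i!$$
for some $C$. But $f_i(q_0)\to q_0\ne0$ by dominated convergence. This is a contradiction.

**Step 4: a modular form.** Let $i$ be minimal with $\mu_i=0$, and put $\kappa=k-2i$. Then $f_i$ is a constant multiple of $\partial^if$, so
$$f_i\in\overline{\mathbf Q}[\mathbf E,f,1/P_Y(\mathbf E,f)].$$
The series $P_Y(\mathbf E,f)$ has coefficients in a number field, with bounded denominators. The coefficients of its inverse are thus integral outside finitely many primes. Hence the coefficients of $f_i$ are integral outside a finite set $\Sigma'\supset\Sigma$. Put
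$$h=\prod_{r\in\Sigma'}(1-\Pi_r)f_i=\sum_{n\text{ prime to }\Sigma'}a_nn^{-i}q^n .$$
Then $h\in\mathcal O_L[[q]]\cap\mathcal K'$, $\partial h=0$ and $Hh=\kappa h$.

The action of $G_{\mathbf Q}$ on coefficients preserves $\mathcal K'$ and commutes with $\partial$ and $H$. For $\beta\in\mathcal O_L$, the series $u=\operatorname{Tr}_{L/\mathbf Q}(\beta h)\in\mathbf Z[[q]]$ therefore also satisfies $\partial u=0$ and $Hu=\kappa u$. It has finite size, so it is holomorphic on the upper half plane.

Let $u^m+c_1u^{m-1}+\dots+c_m=0$ be its minimal equation over $\mathcal K$. Applying $\partial$ and $H-m\kappa$, and using minimality, we find $\partial c_j=0$ and $Hc_j=j\kappa c_j$. Thus $c_j$ is a meromorphic modular form of level one and weight $j\kappa$. All the functions $u|_\kappa\gamma$, for $\gamma\in SL_2(\mathbf Z)$, are then roots of the same equation. So $u$ is modular for a subgroup of finite index, and meromorphic at the cusps.

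Since $\delta<1/2$, the size bound gives $|u(x+\sqrt{-1}\,y)|\le\exp(o(1/y))$ as $y\to0$. A pole at a cusp $x\in\mathbf Q$ would give growth at least $\exp(c/y)$ with $c>0$. Hence $u$ is holomorphic at all cusps. By [CDT] it is a congruence form.

The series $h$ is an $L$-linear combination of such $u$, and is invariant under $z\mapsto z+1$. Thus $h\in M_\kappa(N)$ for some $N$, which we take divisible by the primes of $\Sigma'$. As $h=q+\cdots$, we have $\kappa\ge1$.

**Step 5: the eigenvalues.** For $r\nmid N$ put $g=r^{\kappa-1}\langle r\rangle h-r^{-2i}d_rh$. The Euler product of $h$ and the formula $T_r=U_r+r^{\kappa-1}V_r\langle r\rangle$ give
$$V_rg=T_rh-r^{-i}a_rh\in M_\kappa(N).$$
A form of positive weight on $\Gamma_1(N)$ that is a series in $q^r$, with $r\nmid N$, is zero [Mi, Theorem 4.6.4]. So $g=0$ and $T_rh=r^{-i}a_rh$. This proves (1). $\square$

## 4. Proof of Theorem A

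### 4.1. Congruences with modular forms

Khare's theorem [Kh1, Theorem 1] says that a one-dimensional compatible system comes from an algebraic Hecke character. Apply it to $(\det\rho_\lambda)$. After enlarging $S$, we get
$$d_r=\varepsilon(r)r^{k-1}\qquad(r\notin S)$$
for a Dirichlet character $\varepsilon$ and an integer $k$. Integrality gives $k\ge1$. In particular, the $d_r$ are nonzero and have moderate growth.

Fix a member $\rho_{\lambda_0}$ of the system with odd residue characteristic $p_0$. Fix a prime $\ell\ge5$ outside $S\cup\{p_0\}$. Let $f$ be the Euler series for $\Sigma=S\cup\{\ell\}$.

For each prime $p$, fix an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$. It determines a prime $\lambda$ of $L$. In this section, congruences between series or their coefficients are taken modulo the maximal ideal of $\overline{\mathbf Z}_p$.

**Lemma 3.** *There are an integer $N$ divisible by $\ell$, and a set $\mathcal P$ of primes $p\geq5$ not dividing $N$, with*
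$$\sum_{p\in\mathcal P,\ p\le x}\log p\gg x\qquad(x\to\infty), \tag{8}$$
*such that the following holds. For each $p\in\mathcal P$ there are integers $2\le\kappa\le p+1$ and $0\le b\le p-2$, and a form $h\in M_\kappa(N)\cap q\overline{\mathbf Z}_p[[q]]$, with*
$$a_n\equiv n^bh[n]\quad(p\nmid n),\qquad\qquad \kappa+2b\equiv k\pmod{p-1}. \tag{9}$$

*Proof.* We first choose primes for which the conductor is bounded. Put $e=2\cdot[L:\mathbf Q]!$. For $v\in S$, let $t_v=\operatorname{ord}_v((1+v)^e-1)$. Let $\mathcal P$ consist of the sufficiently large primes satisfying
$$p\equiv1+v\pmod{v^{t_v+1}}\qquad\text{for all }v\in S.$$
The prime number theorem in progressions gives (8).

For $p\in\mathcal P$ we have $\operatorname{ord}_v(p^e-1)=t_v$, and hence $\operatorname{ord}_v|GL_2(\mathbf F_\lambda)|\le2t_v$. Let $G_0\supset G_1\supset\cdots$ be the ramification groups at $v$ in the image of $\rho_\lambda$. The standard bound on the different [Se3, III §6 and IV §1] gives
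$$\sum_{j\ge1}(|G_j|-1)\le|G_0|\operatorname{ord}_v|G_0|\le 2t_v|G_0|.$$
The Artin conductor of $\rho_\lambda$ therefore has exponent at most $2+8t_v$ at $v$. So its prime-to-$p$ part divides a fixed integer $N_0$.

Suppose $\rho_\lambda$ is absolutely irreducible. Some twist $\chi^{-b}\otimes\rho_\lambda$ has Serre weight $\kappa\in[2,p+1]$. By Serre's conjecture [Se2], proved in [KW, Ki1], this twist arises from a newform of weight $\kappa$ and level dividing $N_0$.

Otherwise, write $\rho_\lambda=\chi^b\otimes(\psi_1\oplus\psi_2\chi^{\kappa-1})$ over $\overline{\mathbf F}_p$, with $3\le\kappa\le p+1$ and $\psi_1,\psi_2$ unramified at $p$. Oddness gives $\psi_1\psi_2(-1)=(-1)^\kappa$. In this case use the Eisenstein series of weight $\kappa$ attached to the Teichmüller lifts of $\psi_1,\psi_2$.

In both cases, obtain $h$ by deleting all coefficients whose index is divisible by a prime of $\Sigma$. Its level divides a fixed $N$ whose prime divisors are those of $\Sigma$. Comparing Euler factors gives the first congruence in (9). Comparing determinants on inertia at $p$ gives the second. $\square$

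The data $h,\kappa,b$ depend on $p$. By (9),
$$\theta^if\equiv\theta^{b+i}h\qquad(i\ge1). \tag{10}$$

By a *mod $p$ form* we mean the reduction of a $p$-integral modular form on $\Gamma_1(N)$. We use the following classical facts [Sw, St].

* $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2$. The operator $\theta$ takes mod $p$ forms of weight $j$ to mod $p$ forms of weight $j+p+1$.
* The reductions $\mathsf A$ and $\mathsf B$ of $E_{p-1}$ and $E_{p+1}$ have no common zero on $X_1(N)_{\overline{\mathbf F}_p}$.
* A nonzero mod $p$ form of weight $j$ vanishes to order $O_N(j)$ at $q=0$, uniformly in $p$. This is Sturm's bound.

### 4.2. A linear functional equation

For $0\le j<\ell$, let $e_j=\Delta^jE_4^{3(\ell-1-j)}=q^j+\cdots$. Let $M=\ell^m$. For $0\le j<M$ with base $\ell$ digits $j_0,\dots,j_{m-1}$, put
$$g_j=\prod_{s=0}^{m-1}e_{j_s}(q^{\ell^s})=q^j+\cdots,\qquad \Lambda_jF=U_\ell^m(g_jF).$$
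The operator $\Lambda_j$ is the composite of the operators $F\mapsto U_\ell(e_{j_s}F)$, for $s=0,\dots,m-1$. Hence it preserves modular and quasimodular forms of level $N$, raises weights by $w=12(\ell-1)m$, and satisfies
$$\partial\Lambda_j=M\Lambda_j\partial. \tag{11}$$
The point is that there are $M$ such operators, while the weight increases only by $O(\log M)$.

**Lemma 4.** *For large $m$ there are $c_j\in\mathcal O_L$, not all zero, indexed by $0\le j<M$ with $\ell\nmid j$, such that $\Lambda=\sum c_j\Lambda_j$ satisfies*
$$\Lambda\theta^if=0\qquad(i=1,2,3,4).$$

*Proof.* We must show that the series
$$F_j=\sum_{i=1}^4q^{i-1}(\Lambda_j\theta^if)(q^4)\qquad(\ell\nmid j)$$
are linearly dependent. There are at least $M/2$ of them, and they have size $O(mM^\delta)$. If they are independent, Lemma 1 gives $F=\sum c_jF_j=\alpha q^n+\cdots$ with $\alpha\neq0$ and
$$n\ge M/6,\qquad\log|N_{L/\mathbf Q}\alpha|\ll n^{2\delta}\log n. \tag{12}$$

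Each of the four series $\sum_jc_j\Lambda_j\theta^if$ vanishes to order at least $(n-3)/4$. For $p\in\mathcal P$, (10) shows that it reduces to a mod $p$ form of weight $O(m+p^2)$. Since $m\ll\log n$, Sturm's bound shows that these reductions vanish when $p\le c\sqrt n$, for a fixed $c>0$ and large $m$.

All such $p$ divide $N_{L/\mathbf Q}\alpha$. By (8), $\log|N_{L/\mathbf Q}\alpha|\gg\sqrt n$. This contradicts (12) for large $m$. $\square$

Fix $m$ and $\Lambda$ as in Lemma 4. Thus $\Lambda F=U_\ell^m(gF)$, where $g=\sum c_jg_j$ is nonzero and has order prime to $\ell$.

### 4.3. The twists are bounded

**Lemma 5.** *Let $p\in\mathcal P$ and $W<4(p+1)$. Let $G=\sum_jG_jE_2^j\in QM_W(N)$, where the modular forms $G_j$ are $p$-integral. If $\partial^iG\equiv0$ for $i=0,1,2,3$, then $G_j\equiv0$ for all $j$.*

*Proof.* Regard the reductions $\overline G_j$ as sections of powers of the Hodge bundle $\omega$ on the smooth connected curve $X_1(N)_{\overline{\mathbf F}_p}$. Put $R(X)=\sum\overline G_jX^j$.

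For $i\le3$, the rational section $R^{(i)}(\mathsf B/\mathsf A)$ of $\omega^{W-2i}$ has zero $q$-expansion, so it is zero. As $p\ge5$, it follows that $(\mathsf AX-\mathsf B)^4$ divides $R$ over the function field.

Trivialize $\omega$ near any closed point. The polynomial $\mathsf AX-\mathsf B$ is primitive over the local ring. By Gauss's lemma, the quotient $R/(\mathsf AX-\mathsf B)^4$ has regular coefficients there. Its coefficient of $X^j$ is therefore a global section of $\omega^{W-4(p+1)-2j}$. This bundle has negative degree, so $R=0$. $\square$

**Proposition 6.** *There is an integer $b_0\geq0$ such that, for every $p\in\mathcal P$, the integer $b$ of Lemma 3 is congruent modulo $p-1$ to an integer in $[-b_0,b_0]$.*

*Proof.* We first find a positive multiple $I$ of $M$ such that the numbers
$$g[I-u]\,a_u\qquad(1\le u\le I) \tag{13}$$
are not all zero. The field cut out by $\rho_{\lambda_0}$ is unramified at $\ell$, whereas $\mathbf Q(\mu_M)$ is totally ramified there. These fields are thus linearly disjoint. By Chebotarev there is a prime $r\notin\Sigma\cup\{p_0\}$ with
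$$r\equiv-\operatorname{ord}g\pmod M,\qquad\rho_{\lambda_0}(\mathrm{Frob}_r)=1.$$
Then $a_r\equiv2\pmod{\lambda_0}$, so $a_r\ne0$. Take $I=r+\operatorname{ord}g$.

It suffices to treat large $p$. So assume that $p>\max(I,w)$ and that the numbers (13) do not all reduce to zero. We may also assume $I\le b\le p-6$, since otherwise there is nothing to prove.

Put $a=b+4$ and $G=\Lambda\theta^ah$. This is a quasimodular form of weight $w+\kappa+2a<4(p+1)$. By (5) and (11), we have $\partial^{a+1}G=0$ and
$$\partial^iG=M^i\gamma_i\,\Lambda\theta^{a-i}h,\qquad\gamma_i=\prod_{j=0}^{i-1}(a-j)(a+\kappa-1-j)\qquad(0\le i\le a).$$
Thus $G$ has degree at most $a<p$ in $E_2$, and every $\partial^iG$ is $p$-integral. Descending induction on $j$ shows that its coefficients $G_j$ are $p$-integral.

For $i\le3$ we have $\theta^{a-i}h\equiv\theta^{4-i}f$. So $\partial^iG\equiv0$ by Lemma 4. Lemma 5 now gives
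$$\gamma_i\,\Lambda\theta^{a-i}h\equiv0\qquad\text{for all }0\le i\le a. \tag{14}$$

By (9), the coefficient of $q^{I/M}$ in $\Lambda\theta^{a-i}h$ is congruent to
$$\sum_{u=1}^Ig[I-u]\,a_u\,u^{4-i}.$$
The residues $u^{-1}$, for $1\le u\le I$, are distinct. By the Vandermonde determinant, this sum has nonzero reduction for some $0\le i<I$. For that $i$, (14) gives $p\mid\gamma_i$.

Hence $p$ divides $(a-j)(a+\kappa-1-j)$ for some $0\le j<I$. Since $0<a-j<p$ and $0<a+\kappa-1-j<2p$, we must have $a+\kappa-1-j=p$. Together with $\kappa+2b\equiv k\pmod{p-1}$, this gives
$$b\equiv k+2-j\pmod{p-1}.$$
The right side is bounded independently of $p$. $\square$

### 4.4. The algebraic relation

Put $\tilde f=\theta^{b_0+1}f$ and $\tilde k=k+2(b_0+1)$. Then $\tilde f$ is the Euler series of the data $(r^{b_0+1}a_r,\ r^{2b_0+2}d_r)$.

By Proposition 6, for each $p\in\mathcal P$ we have $\tilde f\equiv\theta^jh$, where $1\le j\le2b_0+1$ and $\kappa+2j\equiv\tilde k\pmod{p-1}$. So $\tilde f$ reduces to a mod $p$ form whose weight is $O(p)$ and congruent to $\tilde k$ modulo $p-1$.

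For a large integer $D$, consider the monomials
$$E_2^{i_1}E_4^{i_2}E_6^{i_3}\tilde f^{\,i_4},\qquad 2i_1+4i_2+6i_3+\tilde ki_4=2D.$$
There are $\gg D^3$ of them, and they have size $O(D)$. If they are linearly independent, Lemma 1 gives a combination $F=\alpha q^n+\cdots$ with $\alpha\ne0$ and
$$n\gg D^3,\qquad\log|N_{L/\mathbf Q}\alpha|\ll Dn^\delta\ll n^{1/3+\delta}.$$

For $p\in\mathcal P$, each monomial reduces to a mod $p$ form whose weight is $O(Dp)$ and congruent to $2D$ modulo $p-1$. Multiplying by powers of $E_{p-1}$ makes these weights equal. Thus $F$ reduces to a mod $p$ form of weight $O(Dp)$. By Sturm's bound, $F\equiv0$ whenever $p\le cn/D$, for a fixed $c>0$. Now (8) gives
$$\log|N_{L/\mathbf Q}\alpha|\gg n/D\gg n^{2/3},$$
a contradiction for large $D$.

The monomials are therefore dependent, and Proposition 2 applies to $\tilde f$. Untwisting gives (1) for some eigenform $h$ and some $i\in\mathbf Z$.

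It remains to see that $i\ge0$. For $r$ outside a finite set, integrality of $a_r$ shows that $r^{-i}$ divides $a_r(h)$. We do not use this divisibility. Instead we apply the congruences once more, now to $f$ itself.

Suppose $i<0$. Enlarge $\Sigma$ and delete the corresponding coefficients of $h$, so that $a_n=n^ih[n]$ for all $n\geq1$, and $h\in M_\kappa(N')$ for some $N'$. Let $p\ge5$ be a prime not dividing $N'$, with $p\notin\Sigma$ and $p>1-i$. Put $f^{[p]}=\sum_{p\nmid n}a_nq^n$. Then $f^{[p]}\equiv\theta^{p-1+i}h$ is a mod $p$ form, whose weight may be of order $p^2$. This bound is too large for the count above, so a different argument is needed. It is supplied by the following lemma, proved in §6.3 by the method of Theorem B.

**Lemma 7.** *Suppose that (1) holds for an eigenform $h$ and some $i\in\mathbf Z$, and that $a_r,d_r\in\mathcal O_L$ for almost all $r$. Then the polynomials $X^2-a_rX+d_r$ are classical.*

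Sections 5 and 6 do not use Theorem A. So Lemma 7 completes the proof that the Frobenius polynomials are classical.

### 4.5. Khare's conjectures

By (1), Chebotarev and Brauer–Nesbitt, every $\rho_\lambda$ is the semisimplified reduction of the Tate twist $\rho_{h,\lambda}(i)$. These representations form a strictly compatible system. They are defined over $L_\lambda$, because their traces are and complex conjugation has the distinct eigenvalues $\pm1$.

They are also motivic. They come from Hecke characters if $h$ is Eisenstein, from an Artin representation if $\kappa=1$ [DS], and from Scholl's motive otherwise [Sc]. This proves Conjecture 1 and the lifting assertion of Conjecture 2.

For almost all $\lambda$, reduction preserves the prime-to-$p$ conductor. This is clear if $h$ is Eisenstein or $\kappa=1$, since inertia away from $p$ then acts through a fixed finite group. In the remaining case, take $h$ to be a newform. Its reductions are absolutely irreducible for almost all $\lambda$ [Ri]. If the conductor dropped infinitely often, level lowering and the pigeonhole principle would give a newform of weight $\kappa$ and smaller level, congruent to $h$ modulo infinitely many primes. This contradicts strong multiplicity one.

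The conductor of $\rho_\lambda$ is thus independent of $\lambda$, with finitely many exceptions. It follows that (1) holds at every $r$ outside the original set $S$. If almost all $\rho_\lambda$ are irreducible, then $h$ is cuspidal, and purity follows from the theorems of Deligne and Deligne–Serre. The integrality assertion holds by hypothesis. This proves Theorem A. $\square$

## 5. A Sturm bound for quasimodular forms

Fix a prime $p$. For a bounded series $Q$ with coefficients in a finite extension of $\mathbf Q_p$, put $\|Q\|=\max_n|Q[n]|_p$. If $Q\ne0$, let $\nu(Q)$ be the least $n$ at which the maximum is attained.

Thus $\nu(Q)$ is the order of the reduction of $Q$, once $Q$ is scaled to have norm one. It follows that $\nu$ is additive on products, and that series with distinct values of $\nu$ are linearly independent.

**Proposition 8.** *For every $\epsilon>0$ and every nonzero $Q\in QM_{\le W}(N)$ with coefficients in $\overline{\mathbf Q}_p$,*
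$$\nu(Q)\ll_{N,\epsilon}(W+1)^{3+\epsilon}.$$

The exponent $3$ is optimal, by a dimension count. Craig [Cr] proved a bound $O(W^5\log W)$ for pure weight and level one. Our application needs mixed weights, arbitrary level, and an exponent below $4$.

*Proof.* We may assume that $N$ is even and $n=\nu(Q)\ge2$. Put $m=\lceil\log_2n\rceil$. Define $Q_0=Q$ and
$$Q_{j+1}=\begin{cases}U_2Q_j&\text{if }\nu(Q_j)\text{ is even},\\ U_2(\Delta Q_j)&\text{if }\nu(Q_j)\text{ is odd}.\end{cases}$$
Then $Q_j\in QM_{\le W+12j}(N)$, and $n_j:=\nu(Q_j)=\lceil n/2^j\rceil$.

We have $n_m=1$ and $n_j\le2n_{j+1}$. Descending induction gives $n_j\le1+\sum_{i>j}n_i$. Hence every integer from $0$ to $n$ is the sum of a subfamily of $n_0,\dots,n_m$.

The corresponding products of the $Q_j$ give $n+1$ linearly independent elements of $QM_{\le(m+1)(W+12m)}(N)$. By (3),
$$n\ll_N(W+1)^3(\log n)^6.$$
The proposition follows. $\square$

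## 6. Proof of Theorem B

Take $\Sigma$ to contain $p$, the primes dividing the tame level, and all the exceptional primes in the hypotheses. Let $f$ be the Euler series. Write $\mathcal O$ for the ring of integers of $L_\lambda$.

For a quasimodular form $Q=\sum_jQ^{(j)}$, with $Q^{(j)}$ of weight $j$, put $[x]Q=\sum_jx^jQ^{(j)}$.

### 6.1. Approximation by quasimodular forms

**Proposition 9.** *There are an integer $N$, divisible by every prime of $\Sigma$, and a constant $C$ with the following property. For every $t\ge1$ there is $Q_t\in QM_{\le Ct}(N)$, with coefficients in $\overline{\mathbf Q}_p$, such that*
$$\|f-Q_t\|\le p^{-t},\qquad \|rd_rf-[r]Q_t\|\le p^{-t}\quad\text{for all primes }r\equiv1\ (\mathrm{mod}\ N). \tag{15}$$

*Proof.* Put $K_s=1+p^sM_2(\mathbf Z_p)$ and $K=K_2$. Let $Y$ be the open modular curve of level $K^pK$.

The space $\widetilde H^1=\widetilde H^1(K^p,L_\lambda)$ is an admissible Banach representation of $K$. It is the first cohomology of $Y$ with coefficients in the local system attached to the space $\mathcal C(K)$ of continuous $L_\lambda$-valued functions on $K$; see [Em1, §2]. Since $Y$ has the homotopy type of a finite graph, cellular cochains give a continuous $K$-equivariant surjection
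$$\pi:\mathcal C(K)^d\longrightarrow\widetilde H^1.$$

By Schneider and Teitelbaum [ST, Theorem 7.1], locally analytic vectors are dense in every admissible Banach representation of $K$, and passing to them is an exact functor. The eigenspace of $\rho$ is a nonzero closed subrepresentation. It therefore contains a locally analytic vector $v\ne0$, and $v=\pi(c)$ for a tuple $c$ of locally analytic functions.

Fix $s$ large. Let $\mathcal C_W$ be the space of functions whose restriction to each coset of $K_s$ is a polynomial of degree at most $W$ in the matrix coordinates. According to the convention for local systems, we use the entries of the matrix or of its inverse, so that linear polynomials give copies of the relative $H^1$ of the universal elliptic curve.

If $c$ is analytic on the cosets of $K_{s-1}$, its Taylor terms of degree $j$ on the cosets of $K_s$ have norm $O(p^{-j})$. Truncation gives $c_W\in\mathcal C_W^d$ with
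$$\|v-\pi(c_W)\|\ll p^{-W}. \tag{16}$$
The space $\mathcal C_W$ is stable under translations. So $\pi(c_W)$ lies in the image of the Hecke-equivariant map $H^1(Y,\mathcal C_W)\to\widetilde H^1$.

By Shapiro's lemma, $H^1(Y,\mathcal C_W)$ is the cohomology at the fixed level $K^pK_s$ of a sum of local systems
$$\operatorname{Sym}^{\kappa-2}\otimes\det{}^{a},\qquad \kappa\ge2,\quad a\ge0,\quad\kappa-2+2a\le W.$$
By Eichler–Shimura, the polynomial algebra $\mathbf T=\mathcal O[T_r,S_r:r\notin\Sigma]$ acts semisimply on it. Its systems of eigenvalues have the form
$$y(T_r)=r^aa_r(g),\qquad y(S_r)=r^{\kappa-2+2a}\psi_g(r), \tag{17}$$
where $g$ is a cuspidal or Eisenstein eigenform of weight $\kappa$ and character $\psi_g$, of level bounded independently of $W$.

Define $T_n\in\mathbf T$ by the Euler product (2), with $T_r$ and $rS_r$ in place of $a_r$ and $d_r$. Then $\sum y(T_n)q^n$ is obtained from $\theta^ag$ by deleting the coefficients whose index is divisible by a prime of $\Sigma$. So
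$$\sum_ny(T_n)q^n\in QM_{\kappa+2a}(N) \tag{18}$$
for an $N$ independent of $W$ and $y$. We take $N$ divisible by the primes of $\Sigma$ and the levels of all the $g$.

Let $\mathbf T_W$ be the image of $\mathbf T$ in $\operatorname{End}H^1(Y,\mathcal C_W)$. The action is semisimple with integral eigenvalues, so $\mathbf T_W$ is reduced and is finite free over $\mathcal O$.

Let $x:\mathbf T\to\mathcal O$ be the system of eigenvalues of $v$. Elements of $\mathbf T$ have operator norm at most one on $\widetilde H^1$. If $\tau\in\mathbf T$ maps to zero in $\mathbf T_W$, then (16) gives
$$|x(\tau)|_p\,\|v\|=\|\tau(v-\pi(c_W))\|\ll p^{-W}.$$
For $W=t+O(1)$, the map $x\bmod p^t$ therefore factors through $\mathbf T_W$. Lift it to an $\mathcal O$-linear map $\varphi:\mathbf T_W\to\mathcal O$, and put
$$Q_t=\sum_n\varphi(T_n)q^n.$$
Then $Q_t\equiv f\pmod{p^t}$. Since $\mathbf T_W$ is reduced, $\varphi$ is a $\overline{\mathbf Q}_p$-linear combination of its characters $y$. By (18), $Q_t\in QM_{\le W+2}(N)$.

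Finally, if $r\equiv1\pmod N$, then $y(r^2S_r)=r^{\kappa+2a}$ by (17). Hence
$$[r]Q_t=\sum_n\varphi(r^2S_rT_n)q^n\equiv rd_rf\pmod{p^t}.\qquad\square$$

### 6.2. The algebraic relation

Theorem B follows from Proposition 9 and the next result.

**Proposition 10.** *Let $f$ be an Euler series as in §2.1. Suppose there are $C$, an integer $N$ divisible by $p$ and by the primes of $\Sigma$, and forms $Q_t\in QM_{\le Ct}(N)$ satisfying (15). Then the polynomials $X^2-a_rX+d_r$ are classical.*

*Proof.* **Algebraicity.** Put $u_0=Q_1$ and $u_j=p^{-j}(Q_{j+1}-Q_j)$ for $j\geq1$. Then
$$f=\sum_{j\ge0}p^ju_j,\qquad\|u_j\|\le1,\qquad u_j\in QM_{\le C(j+1)}(N). \tag{19}$$

Suppose that $E_2,E_4,E_6,f$ are algebraically independent over $L$. Apply Lemma 1 to their monomials of degree at most $D$. We obtain a combination $F=\alpha q^n+\cdots$ with $\alpha\ne0$ and
$$n\gg D^4,\qquad\log|N_{L/\mathbf Q}\alpha|\ll Dn^\delta.$$
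Let $t\geq1$ be minimal with $p^{-t}<|\alpha|_p$. Since $|\alpha|_p\ge|N_{L/\mathbf Q}\alpha|^{-1}$, we have $t\ll Dn^\delta$.

Substitute (19) into $F$, expand, and discard all terms in which the total exponent of $p$ is at least $t$. This gives $Q\in QM_{\le W}(N)$ with
$$\|F-Q\|\le p^{-t},\qquad W\ll D+t\ll n^{1/4+\delta}.$$
The coefficients of $Q$ before $q^n$ have absolute value at most $p^{-t}$, whereas $|Q[n]|_p=|\alpha|_p>p^{-t}$. So $\nu(Q)\ge n$. Proposition 8 yields
$$n\ll n^{(1/4+\delta)(3+\epsilon)}.$$
Since $\delta<1/12$, the exponent on the right is less than one for small $\epsilon$. This is impossible for large $D$.

The ideal of relations among $E_2,E_4,E_6,f$ is therefore nonzero. As the first three are algebraically independent, it is generated by one irreducible polynomial $P\in L[X_1,X_2,X_3,Y]$.

**Homogeneity.** We use Katz's ring of generalized $p$-adic modular functions [Ka, Chapter V]. The group $\mathbf Z_p^\times$ acts on this ring by automorphisms. By the $q$-expansion principle, these preserve the norm $\|\cdot\|$. After extending scalars, the ring contains $E_2$, on which $x$ acts by $x^2$. It also contains $M_j(N)$, on which $x\in1+N\mathbf Z_p$ acts by $x^j$. Consequently, for $x\in1+N\mathbf Z_p$, the operator $[x]$ is an isometric ring automorphism of the quasimodular forms of level $N$.

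Choose a prime $r\equiv1\pmod N$ unramified in $L$. We have $\|P(\mathbf E,Q_t)\|\to0$. Apply $[r]$, use (15), and let $t\to\infty$. We get
$$P(r^2E_2,\ r^4E_4,\ r^6E_6,\ rd_rf)=0.$$
Thus $P(r^2X_1,r^4X_2,r^6X_3,rd_rY)$ is divisible by $P$, and so is a scalar multiple of $P$.

The number $r^{2i_1+4i_2+6i_3}(rd_r)^{i_4}$ is therefore the same for all monomials $X_1^{i_1}X_2^{i_2}X_3^{i_3}Y^{i_4}$ occurring in $P$. Take its valuation at a prime $\mathfrak r\mid r$ of $L$. This shows that $P$ is homogeneous for the weights $2,4,6,k$, where $k=\operatorname{ord}_{\mathfrak r}(rd_r)\in\mathbf Z$. Proposition 2 completes the proof. $\square$

### 6.3. Proof of Lemma 7

We may assume $i=-j<0$. The numbers $a_r,d_r$ have polynomial growth, by (1). Fix any prime $p$. Choose $\Sigma$ to contain $p$, the primes dividing the level of $h$, and all exceptional primes. Delete the coefficients of $h$ whose index is divisible by a prime of $\Sigma$. Then $h\in M_\kappa(N)$ for an $N$ divisible by its original level and by the primes of $\Sigma$, and the Euler series satisfies $\theta^jf=h$.

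The polynomials $X^j$ and $(1-X^{p-1})^t$ generate the unit ideal of $\mathbf Z[X]$. So there is $R_t\in\mathbf Z[X]$, of degree less than $(p-1)t$, such that
$$R_t(n)\,n^j\equiv1\pmod{p^t}\qquad\text{whenever }p\nmid n.$$
Put $Q_t=R_t(\theta)h$. This is a quasimodular form of level $N$ and weight $O(t)$, and $Q_t\equiv f\pmod{p^t}$. For a prime $r\equiv1\pmod N$,
$$[r]Q_t=r^\kappa R_t(r^2\theta)h\equiv r^{\kappa-2j}f=rd_rf\pmod{p^t}.$$
Thus (15) holds, and Proposition 10 applies. $\square$

## References

[Ca] F. Calegari, *Irrationality of certain $p$-adic periods for small $p$*, Int. Math. Res. Not. (2005).

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025); arXiv:2109.09040.

[Cr] W. Craig, *New types of Sturm bounds via $p$-adic transfer methods*, arXiv:2602.10240.

[DS] P. Deligne, J-P. Serre, *Formes modulaires de poids 1*, Ann. Sci. École Norm. Sup. 7 (1974).

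[Em1] M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).

[Em2] M. Emerton, *Local-global compatibility in the $p$-adic Langlands programme for $GL_{2/\mathbf Q}$*, preprint (2011).

[He] G. Henniart, *Représentations $\ell$-adiques abéliennes*, Progr. Math. 22, Birkhäuser, 1982.

[Ka] N. Katz, *$p$-adic interpolation of real analytic Eisenstein series*, Ann. of Math. 104 (1976).

[Kh1] C. Khare, *Compatible systems of mod $p$ Galois representations II*, arXiv:math/0210390.

[Kh2] C. Khare, *Reciprocity law for compatible systems of abelian mod $p$ Galois representations*, Canad. J. Math. 57 (2005); arXiv:math/0309292.

[KW] C. Khare, J-P. Wintenberger, *Serre's modularity conjecture I, II*, Invent. Math. 178 (2009).

[Ki1] M. Kisin, *Modularity of 2-adic Barsotti–Tate representations*, Invent. Math. 178 (2009).

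[Ki2] M. Kisin, *The Fontaine–Mazur conjecture for $GL_2$*, J. Amer. Math. Soc. 22 (2009).

[Mi] T. Miyake, *Modular Forms*, Springer, 1989.

[Pa1] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022); arXiv:2008.07099.

[Pa2] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv:2209.06366.

[PZ] A. Perelli, U. Zannier, *On recurrent mod $p$ sequences*, J. Reine Angew. Math. 348 (1984).

[Ri] K. Ribet, *On $\ell$-adic representations attached to modular forms II*, Glasgow Math. J. 27 (1985).

[ST] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).

[Sc] A. Scholl, *Motives for modular forms*, Invent. Math. 100 (1990).

[Se1] J-P. Serre, *Abelian $\ell$-adic Representations and Elliptic Curves*, Benjamin, 1968.

[Se2] J-P. Serre, *Sur les représentations modulaires de degré 2 de $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$*, Duke Math. J. 54 (1987).

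[Se3] J-P. Serre, *Local Fields*, Springer, 1979.

[St] J. Sturm, *On the congruence of modular forms*, Lecture Notes in Math. 1240, Springer, 1987.

[Sw] H. P. F. Swinnerton-Dyer, *On $\ell$-adic representations and congruences for coefficients of modular forms*, Lecture Notes in Math. 350, Springer, 1973.

[Wa] M. Waldschmidt, *Transcendance et exponentielles en plusieurs variables*, Invent. Math. 63 (1981).

[Za] D. Zagier, *Elliptic modular forms and their applications*, in *The 1-2-3 of Modular Forms*, Springer, 2008.
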